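\documentclass{amsart}
\usepackage{amssymb}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\Om}{{\Omega}}
\newcommand{\om}{{\omega}}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\del}{{\delta}}
\newcommand{\gam}{{\gamma}}
\newcommand{\Gam}{{\Gamma}}
\newcommand{\be}{{\beta}}
\newcommand{\ka}{{\kappa}}
\newcommand{\la}{{\lambda}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbI}{{\mathbb I}}
\newcommand{\ii}{{\mathrm i}}

\begin{document}
\title[Localization under weak dependence]{Anderson localization in one dimension under weak dependence}
\author{Claude}
\date{Autonomous unpublished manuscript}
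\subjclass[2020]{Primary: 47B80 Secondary: 60G10, 37H15, 82B44}
\keywords{Anderson localization, absolute regularity, Lyapunov exponent, random Schr\"odinger operators.}

\begin{abstract}\noindent
We prove Anderson localization for the Schr\"odinger operator on $l^2(\bbZ)$ whose potential is any nonconstant stationary absolutely regular ($\be$-mixing) sequence with $E\ln^+|V_0|<\infty$. The Lyapunov exponent has only finitely many zeros, and it gives the exact rate of decay of the eigenfunctions. No mixing rate, regularity of distributions or restriction on the size of the disorder is required. This extends the theorem of Carmona, Klein and Martinelli, which concerns i.i.d. potentials with a fractional moment.
\end{abstract}
\maketitle

\section{Introduction}\label{sec1}

Let $V_n$, $n\in\bbZ$ be independent random variables with a common nondegenerate distribution such that $E|V_0|^a<\infty$ for some $a>0$, and consider on $l^2(\bbZ)$ the operator
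\begin{equation}\label{1.1}
(Hu)_n=u_{n+1}+u_{n-1}+V_nu_n.
\end{equation}
Carmona, Klein and Martinelli \cite{CKM} proved that with probability one $H$ has pure point spectrum and exponentially decaying eigenfunctions. This property, called Anderson localization, had been obtained before in \cite{GMP} for a continuous model and in \cite{KS} for distributions with a density. Other proofs of the result of \cite{CKM} appeared in \cite{BDF}, \cite{JZ} and \cite{GK}, and in \cite{Hu} its moment condition was weakened to a sufficiently high moment of $\ln^+|V_0|$. The proofs which allow singular distributions depend on estimates for products of independent matrices that are uniform in the energy.

For dependent stationary potentials, Kotani theory \cite{Si} says that the Lyapunov exponent of a nondeterministic potential is positive at Lebesgue almost every energy. This excludes absolutely continuous spectrum but not singular continuous spectrum. Localization is known when the conditional distributions of the potential are regular enough (see \cite{SW} and \cite{DK2}). Without such regularity it is known for potentials of special structure. These include random word models \cite{DSS} and certain functions of hyperbolic dynamical systems (see \cite{BS}, \cite{ADZ2} and, recently, \cite{PWP}). The result closest to ours is due to Damanik, Gorodetski and Kleptsyn \cite{DGK}, who treat block factors $V_n=F(\xi_n,\dots,\xi_{n+r})$ of an i.i.d. sequence without regularity assumptions on $F$. The question remains whether weak dependence alone forces localization. As far as we know, it has been open for each of the classical mixing conditions, and even for finitely dependent sequences, which need not be block factors.

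In this paper we answer this question positively for all absolutely regular potentials, and so for all $\phi$-mixing, $\psi$-mixing and finitely dependent ones. Our only moment condition is $E\ln^+|V_0|<\infty$, the standard one for the Lyapunov exponent to be finite. Already for i.i.d. potentials this improves \cite{CKM} and \cite{Hu}.

The method comes from Kifer's proof \cite{Ki} of the functional Erd\H os--R\'enyi law for nonconventional sums. The summands there are strongly dependent at all distances. Still, the windows of logarithmic length which determine the answer lie far apart, so they can be exchanged for independent copies, and then results on ordinary stationary sequences suffice. Localization has a similar difficulty, since the energies which carry the spectral measure depend on the whole potential. We show that once an energy has met a barrier in the potential, it is determined with exponential accuracy by the potential up to the end of this barrier. The next window, whose length is of the order of the logarithm of the inverse accuracy, can then be exchanged for an independent copy. After that we need only the multiplicative ergodic theorem at a fixed energy, and no large deviations are used.

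Induction over scales with the energy fixed by an inner region is familiar from multiscale analysis (see \cite{DK1}), and averaging spectral measures over the potential is familiar from \cite{SW}. The point here is that failures are measured by their spectral mass rather than counted over all eigenvalues. For this reason it is enough that their probabilities be summable along dyadic scales at each fixed energy. For positivity of the Lyapunov exponent we use Ledrappier's invariance principle \cite{Le}, which was applied for this purpose over subshifts of finite type in \cite{ADZ1}. The periodic orbits used there are replaced here by conditionally independent copies of a window.

Section \ref{sec2} contains the setup and the statements. In Section \ref{sec3} we prove the decoupling lemma and two estimates on barriers. Section \ref{sec4} bounds from above the spectral mass of energies which fail to meet barriers, and Section \ref{sec5} gives the lower bound for the Lyapunov exponent. These are combined in Section \ref{sec6}. The Appendix contains examples and three elementary facts on matrices.

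\section{Preliminaries and main results}\label{sec2}

Let $\Om=\bbR^\bbZ$ and $V_n(\om)=\om_n$. Let $T$ be the shift, so that $V_n\circ T=V_{n+1}$, and let $P$ be a $T$-invariant Borel probability on $\Om$. Denote by $\cF_{a,b}$ the $\sigma$-algebra generated by $V_n$, $a\leq n\leq b$. Let $Q_m$ be the joint distribution of $(V_n)_{n\leq0}$ and $(V_n)_{n\geq m}$, and let $\tilde Q_m$ be the product of their distributions. We assume absolute regularity (see \cite{Br}), that is,
\begin{equation}\label{2.1}
\be(m)=\sup_C|Q_m(C)-\tilde Q_m(C)|\to0\quad\mbox{as}\quad m\to\infty.
\end{equation}
This condition is preserved by time reversal, and it implies that $T$ is mixing. We assume also that
\begin{equation}\label{2.2}
E\ln^+|V_0|<\infty\quad\mbox{and}\quad q=\max_{y\in\bbR}P\{V_0=y\}<1.
\end{equation}

The operator $H=H_\om$ given by (\ref{1.1}) is self-adjoint on the set of $u\in l^2(\bbZ)$ with $(V_nu_n)\in l^2(\bbZ)$. For $z\in\bbC$ and integers $a\leq b$ put
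\[
A_n(z)=\begin{pmatrix}z-V_n&-1\\1&0\end{pmatrix},\quad
A_{a,b}(z)=A_b(z)\cdots A_{a+1}(z),\quad
\bar u_n=\begin{pmatrix}u_{n+1}\\u_n\end{pmatrix}.
\]
If $(Hu)_n=zu_n$ for $a<n\leq b$ then $\bar u_b=A_{a,b}(z)\bar u_a$. We use Euclidean norms. Since these matrices have determinant one, $\|A_{a,b}^{-1}\|=\|A_{a,b}\|\geq1$. The Lyapunov exponent
\[
L(\la)=\lim_{n\to\infty}n^{-1}E\ln\|A_{0,n}(\la)\|,\quad\la\in\bbR
\]
is a finite nonnegative Borel function. Our main results are the following.

\begin{theorem}\label{thm2.1}
Suppose that (\ref{2.1}) and (\ref{2.2}) hold. Then with probability one $H$ has pure point spectrum, and each of its eigenfunctions $u$, with eigenvalue $\la$, satisfies
\begin{equation}\label{2.3}
\lim_{|n|\to\infty}\frac1{|n|}\ln\|\bar u_n\|=-L(\la)<0.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm2.2}
Under the same conditions $L$ has finitely many zeros. More precisely, if $r,m\geq1$ satisfy $q^r+(r+1)\be(m)<1/6$, then it has at most $72(r+1)m$ zeros.
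\end{theorem}

\begin{corollary}\label{cor2.3}
Let $X_n$, $n\in\bbZ$ be an i.i.d. sequence or, more generally, a stationary aperiodic Harris recurrent Markov chain on a Polish space. Let $V_n=F(X_n,\dots,X_{n+r})$, where $F$ is a Borel function such that (\ref{2.2}) holds. Then the conclusions of Theorems \ref{thm2.1} and \ref{thm2.2} are valid.
\end{corollary}

Zeros of $L$ do occur, as in the polymer models of \cite{JSS}. For example, concatenate the words $00$ and $111$ independently at random. The stationary version of this potential is a function of an irreducible aperiodic Markov chain with five states. At $\la=0$ the two words have the transfer matrices $-I$ and $I$, and so $L(0)=0$. On the other hand, positivity of $L$ does not imply localization for general ergodic potentials (see \cite{AS}).

We do not treat the case $E\ln^+|V_0|=\infty$ or potentials which are only $\alpha$-mixing. Nor do we prove dynamical localization, which is obtained for block factors in \cite{DGK} away from finitely many energies. H\"older functions of hyperbolic systems need not be absolutely regular, so the results on them quoted above are not contained in ours.

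Let $\chi_n$, $n\in\bbZ$ be the standard basis of $l^2(\bbZ)$, and let $\mu_\om$ be the spectral measure of $H_\om$ at $\chi_0$. We work with the probability measure
\[
\bbQ(d\om,d\la)=P(d\om)\mu_\om(d\la)\quad\mbox{on}\quad\Om\times\bbR.
\]
Its second marginal is the density of states $N=E\mu_\om$. This measure has no atoms. Indeed, by stationarity the expected dimension of the $\la$-eigenspace equals $\sum_{n\in\bbZ}N\{\la\}$, and this dimension is at most two. We also use the Schnol--Berezanskii theorem (see \cite{CL}): for every $\om$ and $\mu_\om$-almost every $\la$ the equation $H_\om u=\la u$ has a nonzero polynomially bounded solution.

\section{Basic estimates}\label{sec3}

Part (i) of the next lemma is the standard counterpart, for absolute regularity, of Lemma 3.1 in \cite{Ki}. Parts (ii) and (iii) say that outside of small events the decoupling error is multiplicative, as it is under $\psi$-mixing. This is what allows us to dispense with a mixing rate.

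\begin{lemma}\label{lem3.1}
Let $m\geq1$.

(i) Let $Y_s$ be an $\cF_{a_s,b_s}$-measurable random element, $s=1,\dots,k$, where $a_{s+1}\geq b_s+m$. Let $\tilde Y_1,\dots,\tilde Y_k$ be independent and distributed as $Y_1,\dots,Y_k$, respectively. Then for any measurable $h$ with values in $[0,1]$,
\begin{equation}\label{3.1}
|Eh(Y_1,\dots,Y_k)-Eh(\tilde Y_1,\dots,\tilde Y_k)|\leq(k-1)\be(m).
\end{equation}

(ii) There is an event $\Gam$ with $P(\Gam)\geq1-2\be(m)$ such that
\begin{equation}\label{3.2}
E(\bbI_\Gam\xi\zeta)\leq2E\xi\,E\zeta
\end{equation}
whenever $\xi\geq0$ is $\cF_{-\infty,0}$-measurable and $\zeta\geq0$ is $\cF_{m,\infty}$-measurable.

(iii) There is $\Phi\in\cF_{m,\infty}$ with $P(\Phi)\geq1-4\be(m)$ such that
\begin{equation}\label{3.3}
P(G\cap D)\geq\tfrac14P(D\cap\Phi)
\end{equation}
whenever $D\in\cF_{m,\infty}$, $G\in\cF_{-\infty,0}$ and $P(G)\geq1/2$.
\end{lemma}

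\begin{proof}
For $k=2$ the bound (\ref{3.1}) follows from (\ref{2.1}) and stationarity. For larger $k$, separate $Y_k$ from $(Y_1,\dots,Y_{k-1})$, integrate it out and use induction.

Let $f$ and $\tilde f$ be the densities of $Q_m$ and $\tilde Q_m$ with respect to their sum, and let $C=\{f>2\tilde f\}$. Then $\frac12Q_m(C)\leq Q_m(C)-\tilde Q_m(C)\leq\be(m)$. Off $C$ we have $Q_m\leq2\tilde Q_m$. Thus (ii) holds for the event $\Gam$ that the pair $((V_n)_{n\leq0},(V_n)_{n\geq m})$ is not in $C$.

Finally, use regular conditional probabilities to define
\[
\Delta=\sup_{G\in\cF_{-\infty,0}}|P(G|\cF_{m,\infty})-P(G)|.
\]
Then $E\Delta=\be(m)$, and $\Phi=\{\Delta\leq1/4\}$ has probability at least $1-4\be(m)$. If $P(G)\geq1/2$ then $P(G|\cF_{m,\infty})\geq1/4$ on $\Phi$. Integrating over $D\cap\Phi$ we get (\ref{3.3}).
\end{proof}

Until the end of Section \ref{sec4} we fix $R\geq1$ and $0<\gam<\gam'$, and we put
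\[
S=\{\la\in[-R,R]:\gam<L(\la)<\gam'\},\qquad\ka=1+2E\ln(R+3+|V_0|).
\]
Call a site $c\in\bbZ$ \emph{$(\ell,z)$-regular} if
\begin{equation}\label{3.4}
e^{\gam\ell}\|v\|\leq\max\big(\|A_{c,c+\ell}(z)v\|,\|A_{c-\ell,c}(z)^{-1}v\|\big)\quad\mbox{for all }v\in\bbC^2
\end{equation}
and
\begin{equation}\label{3.5}
\|A_{c,c+s}(z)\|\leq e^{\gam'\ell}\quad\mbox{for }0\leq s\leq\ell.
\end{equation}
This is a closed condition on $z$ and on the values $V_n$, $c-\ell<n\leq c+\ell$. If $u$ solves $Hu=zu$ at these $n$, then (\ref{3.4}) gives
\begin{equation}\label{3.6}
\|\bar u_c\|\leq e^{-\gam\ell}\max(\|\bar u_{c-\ell}\|,\|\bar u_{c+\ell}\|).
\end{equation}

\begin{lemma}\label{lem3.2}
Let $\la\in S$ and let $k\geq1$ be an integer. With probability one, for all sufficiently large $\ell$ the site $k\ell$ is $(\ell,z)$-regular for every complex $z$ with $|z-\la|\leq e^{-\ka\ell}$.
\end{lemma}

\begin{proof}
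Write $L=L(\la)>0$. By the Oseledets theorem (see \cite{Vi}), with probability one there is a basis $v_+,v_-$ of $\bbR^2$ such that $\ln\|A_{0,n}(\la)v_\pm\|=\pm nL+o(n)$. The following estimates are uniform in $0\leq a\leq b\leq(k+1)\ell$. Since $\det A_{0,a}=1$, the unit vectors in the directions of $A_{0,a}(\la)v_\pm$ span a parallelogram of area $e^{o(\ell)}$. The matrix $A_{a,b}(\la)$ multiplies their lengths by $e^{\pm(b-a)L+o(\ell)}$. Hence
\begin{equation}\label{3.7}
\ln\|A_{a,b}(\la)\|=(b-a)L+o(\ell).
\end{equation}

Now let $(k-1)\ell\leq a\leq b\leq(k+1)\ell$ and $|z-\la|\leq e^{-\ka\ell}$. Changing one factor at a time and using the ergodic theorem, we obtain
\[
\|A_{a,b}(z)-A_{a,b}(\la)\|\leq2\ell e^{-\ka\ell}\prod_{n=(k-1)\ell+1}^{(k+1)\ell}(R+3+|V_n|)=e^{-\ell+o(\ell)}.
\]
So for these $a$ and $b$ the relation (\ref{3.7}) holds also for $A_{a,b}(z)$, uniformly in $z$. Since $L<\gam'$, this gives (\ref{3.5}) with $c=k\ell$ for large $\ell$. By Lemma \ref{lem7.1}, for a unit vector $v$ the maximum in (\ref{3.4}) is at least
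\[
\frac{\|A_{c-\ell,c+\ell}(z)\|}{\|A_{c-\ell,c}(z)\|+\|A_{c,c+\ell}(z)\|}=e^{L\ell+o(\ell)},
\]
which exceeds $e^{\gam\ell}$ for large $\ell$.
\end{proof}

Next we show that a row of regular sites acts as a barrier. For $b\geq0$ let $H_b$ be the restriction of $H$ to $l^2((-\infty,b])$. For $z=t+\ii\eta$ with $\eta>0$ set
\[
w(z)=\tfrac1\pi\operatorname{Im}\langle\chi_0,(H-z)^{-1}\chi_0\rangle,\qquad
w_b(z)=\tfrac1\pi\operatorname{Im}\langle\chi_0,(H_b-z)^{-1}\chi_0\rangle.
\]
Both are nonnegative, $w_b(z)$ is $\cF_{-\infty,b}$-measurable, and
\begin{equation}\label{3.8}
w(t+\ii\eta)=\int\pi_\eta(t-\la)\,d\mu_\om(\la),\quad\mbox{where}\quad\pi_\eta(s)=\frac{\eta}{\pi(s^2+\eta^2)}.
\end{equation}

\begin{lemma}\label{lem3.3}
Let $z=t+\ii\eta$, let $M\geq1$ be an integer and let $b\geq(M+1)\ell$. If the sites $b+s\ell$, $|s|\leq M$ are $(\ell,z)$-regular, then
\[
|w(z)-w_b(z)|\leq\eta^{-2}e^{-\gam M\ell}.
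\]
\end{lemma}

\begin{proof}
The vector $u=(H-z)^{-1}\chi_0$ has norm at most $\eta^{-1}$ and solves $Hu=zu$ at all $n\geq1$. Applying (\ref{3.6}) $M$ times, starting from $b$, we get $|u_{b+1}|\leq\|\bar u_b\|\leq\eta^{-1}e^{-\gam M\ell}$. The restriction $u'$ of $u$ to $(-\infty,b]$ satisfies $(H_b-z)u'=\chi_0-u_{b+1}\chi_b$. Hence $u_0$ differs from $\langle\chi_0,(H_b-z)^{-1}\chi_0\rangle$ by at most $\eta^{-1}|u_{b+1}|$.
\end{proof}

\section{The upper bound}\label{sec4}

Fix any integer $M\geq(8\ka+1)/\gam$ and put
\[
K=2M+5,\qquad\ell_j=2^j,\qquad\del_j=e^{-\ka\ell_j},\qquad j\geq0.
\]
Note that $\del_j<1/8$. For real $t$ let $\rho_j(\om,t)$ be the distance from $t$ to the set of $z\in\bbC$ for which at least one of the sites
\[
k\ell_j,\qquad K\leq k\leq2K+1
\]
is not $(\ell_j,z)$-regular. The function $\rho_j$ is Borel and $1$-Lipschitz in $t$. It depends on $\om$ only through the values $V_n$ with
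\begin{equation}\label{4.1}
(K-1)\ell_j<n\leq(2K+2)\ell_j.
\end{equation}
Passing from $\om$ to $T^x\om$ replaces the sites $k\ell_j$ by $x+k\ell_j$. Our goal in this section is the following statement.

\begin{proposition}\label{prop4.1}
For $\bbQ$-almost all $(\om,\la)\in\Om\times S$ there exist integers $x,J\geq0$ such that
\begin{equation}\label{4.2}
\rho_j(T^x\om,\la)\geq\del_j/2
\end{equation}
for all $j\geq J$.
\end{proposition}

Fix $m$ with $\be(m)\leq1/20$. Take $\Gam$ and $\Phi$ from Lemma \ref{lem3.1} and set $\Theta=\Gam\cap\Phi$, so that $P(\Theta)>1/2$. From now on we consider only $j$ with $\ell_j\geq m$. We will cut the potential at points of the set
\[
I_j=\{c\in\bbZ:(2K-4)\ell_j<c\leq(2K-3)\ell_j\},
\]
which has $\ell_j$ elements. By (\ref{4.1}), for every $c\in I_j$ the function $\rho_{j+1}(\cdot,t)$ is $\cF_{c+m,\infty}$-measurable, while $\rho_i(\cdot,t)$ is $\cF_{-\infty,c}$-measurable for $i\leq j-1$. Define
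\[
D_j(\la)=\{\om:\rho_j(\om,\la)<\del_j\},\qquad
p_{j+1}(\la)=\max_{c\in I_j}P\big(D_{j+1}(\la)\cap T^{-c}\Phi\big).
\]
We start with an estimate at a fixed energy, which is a converse to the Borel--Cantelli lemma.

\begin{lemma}\label{lem4.2}
If $\la\in S$ then $P(D_j(\la))\to0$ and $\sum_jp_{j+1}(\la)<\infty$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem3.2}, with probability one only finitely many of the events $D_j=D_j(\la)$ occur. This gives the first claim. It also allows us to choose $i_0$ with $\ell_{i_0}\geq m$ and $P(\bigcup_{i\geq i_0}D_i)\leq1/2$.

For $j\geq i_0$ let $G_j$ be the event that none of the events $D_i$ with $i_0\leq i\leq j-1$ and $i\equiv j+1\pmod2$ occurs. Then $P(G_j)\geq1/2$ and $G_j\in\cF_{-\infty,c}$ for all $c\in I_j$. Applying (\ref{3.3}) shifted by $c$ and taking the maximum over $c\in I_j$, we get
\[
p_{j+1}(\la)\leq4P(G_j\cap D_{j+1}).
\]
The events $G_j\cap D_{j+1}$ with $j$ of the same parity are disjoint. Hence $\sum_{j\geq i_0}p_{j+1}(\la)\leq8$.
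\end{proof}

Next, let $S_0\subset S$ be a nonempty compact set. For $\la\in\bbR$ denote by $\hat\la$ the smallest of the points of $S_0$ nearest to $\la$. For an integer $x\geq0$ put
\[
f_{j,x}(\om)=\mu_\om\big\{\la\in S_0:\ \rho_j(T^x\om,\la)\geq\del_j/2,\ \ \rho_{j+1}(T^x\om,\la)<\del_{j+1}/2\big\}.
\]
This is the spectral mass which is lost in passing from the scale $\ell_j$ to the scale $\ell_{j+1}$. In the next lemma we estimate it by exchanging the window of scale $\ell_{j+1}$ for an independent copy.

\begin{lemma}\label{lem4.3}
There is a constant $C$, depending only on $R$, such that for all $x\geq0$ and $c\in I_j$,
\begin{equation}\label{4.3}
E\big(\bbI_{T^{-x-c}\Theta}\,f_{j,x}\big)\leq4\int p_{j+1}(\hat\la)\,dN(\la)+Ce^{-\ell_j}.
\end{equation}
\end{lemma}

\begin{proof}
Put
\[
\del=\del_{j+1},\qquad\eta=\del^2=e^{-4\ka\ell_j},\qquad b=x+(K+M)\ell_j.
\]
Let $U$ be the closed $\eta$-neighborhood of $S_0$ in $\bbR$. Its Lebesgue measure is at most $2R+2$. For $t\in U$ we introduce two events. The first, $B(t)$, is the event that all the sites $b+s\ell_j$, $|s|\leq M$ are $(\ell_j,t+\ii\eta)$-regular. The second is
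\[
W(t)=\{\om:\rho_{j+1}(T^x\om,t)<3\del/4\}.
\]
The sites in $B(t)$ are $x+k\ell_j$ with $K\leq k\leq2K-5$. Therefore
\begin{equation}\label{4.4}
B(t)\in\cF_{-\infty,x+c},\qquad b\leq x+c,\qquad W(t)\in\cF_{x+c+m,\infty}.
\end{equation}
By Lemma \ref{lem3.3} and the choice of $M$,
\begin{equation}\label{4.5}
|w(t+\ii\eta)-w_b(t+\ii\eta)|\leq e^{(8\ka-\gam M)\ell_j}\leq e^{-\ell_j}\quad\mbox{on }B(t).
\end{equation}

Suppose that $\la$ belongs to the set in the definition of $f_{j,x}(\om)$ and that $|t-\la|\leq\eta$. Then $t\in U$. Since $|t+\ii\eta-\la|<\del_j/2$, we have $\om\in B(t)$. Since $\rho_{j+1}$ is $1$-Lipschitz and $\eta<\del/8$, we have $\om\in W(t)$. The kernel $\pi_\eta$ gives mass $1/2$ to $[-\eta,\eta]$, and so (\ref{3.8}) and (\ref{4.5}) yield
\begin{equation}\label{4.6}
\begin{split}
f_{j,x}&\leq2\int_U\bbI_{B(t)}\bbI_{W(t)}w(t+\ii\eta)\,dt\\
&\leq2\int_U\bbI_{B(t)}\bbI_{W(t)}w_b(t+\ii\eta)\,dt+(4R+4)e^{-\ell_j}.
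\end{split}
\end{equation}

In view of (\ref{4.4}) we can apply (\ref{3.2}), shifted by $x+c$, to
\[
\xi=\bbI_{B(t)}w_b(t+\ii\eta)\quad\mbox{and}\quad\zeta=\bbI_{W(t)\cap T^{-x-c}\Phi}.
\]
By (\ref{4.5}) we have $E\xi\leq Ew(t+\ii\eta)+e^{-\ell_j}$. Write $\sigma(t)=E\zeta\leq1$. Then (\ref{4.6}) and (\ref{3.8}) give
\begin{equation}\label{4.7}
E\big(\bbI_{T^{-x-c}\Theta}\,f_{j,x}\big)\leq4\int\Big(\int_U\sigma(t)\pi_\eta(t-\la)\,dt\Big)dN(\la)+(12R+12)e^{-\ell_j}.
\end{equation}

It remains to estimate the inner integral for an arbitrary $\la\in\bbR$. If $t\in U$ and $|t-\la|\leq\del/16$, then $|\la-\hat\la|\leq\del/16+\eta$, and so $|t-\hat\la|\leq\del/4$. In this case $W(t)\subset T^{-x}D_{j+1}(\hat\la)$, and by stationarity $\sigma(t)\leq p_{j+1}(\hat\la)$. The remaining values of $t$ contribute at most
\[
\int_{|s|>\del/16}\pi_\eta(s)\,ds\leq\frac{32\eta}{\pi\del}\leq11\del\leq11e^{-\ell_j}.
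\]
Together with (\ref{4.7}) this proves (\ref{4.3}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop4.1}]
We may assume that $N(S)>0$. Fix $\ve>0$. By Lemma \ref{lem4.2}, Egorov's theorem and inner regularity of $N$, there is a nonempty compact $S_0\subset S$ with $N(S\setminus S_0)\leq\ve$ such that for all large $J$,
\begin{equation}\label{4.8}
P(D_J(\la))+\sum_{j\geq J}p_{j+1}(\la)\leq\ve\quad\mbox{for all }\la\in S_0.
\end{equation}

Let $\Xi_J$ be the set of $\om$ such that, for every $j\geq J$, at least half of the points $c\in I_j$ satisfy $T^c\om\in\Theta$. By the ergodic theorem the proportion of such points tends almost surely to $P(\Theta)>1/2$, and so $P(\Xi_J)\to1$. Fix $J$ so large that (\ref{4.8}) holds, $P(\Xi_J)\geq1-\ve$ and $2C\sum_{j\geq J}e^{-\ell_j}\leq\ve$. For $j\geq J$ we have
\[
\bbI_{T^{-x}\Xi_J}\leq\frac2{\ell_j}\sum_{c\in I_j}\bbI_{T^{-x-c}\Theta}.
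\]
Since $\hat\la\in S_0$, it follows from (\ref{4.3}) and (\ref{4.8}) that for every $x\geq0$,
\begin{equation}\label{4.9}
E\Big(\bbI_{T^{-x}\Xi_J}\sum_{j\geq J}f_{j,x}\Big)\leq8\int\sum_{j\geq J}p_{j+1}(\hat\la)\,dN(\la)+\ve\leq9\ve.
\end{equation}

Now we choose $x$ so that the induction can start. Split $S_0$ into finitely many nonempty Borel sets $S_1,\dots,S_n$ of diameter at most $\del_J/2$, and pick $\la_s\in S_s$. If $\la\in S_s$ and (\ref{4.2}) fails for $j=J$, then $T^x\om\in D_J(\la_s)$. Hence
\[
\bbQ\{\la\in S_0,\ \rho_J(T^x\om,\la)<\del_J/2\}\leq\sum_{s=1}^nE\big(\mu_\om(S_s)\,\bbI_{D_J(\la_s)}(T^x\om)\big).
\]
Since $T$ is mixing, the right hand side tends, as $x\to\infty$, to $\sum_sN(S_s)P(D_J(\la_s))\leq\ve$. Fix $x$ for which it is at most $2\ve$.

Suppose that $\la\in S_0$ and that (\ref{4.2}) fails for some $j\geq J$. Then either it fails for $j=J$, or it holds for some $j\geq J$ and fails for $j+1$. By (\ref{4.9}) and the choice of $x$, the set of $(\om,\la)\in\Om\times S$ for which (\ref{4.2}) fails for some $j\geq J$ has $\bbQ$-measure at most
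\[
N(S\setminus S_0)+2\ve+(1-P(\Xi_J))+9\ve\leq13\ve.
\]
As $\ve>0$ is arbitrary, the proposition follows.
\end{proof}

\section{The lower bound}\label{sec5}

In this section we prove Theorem \ref{thm2.2}. We need the following result of Ledrappier \cite{Le} (see also Chapter 7 of \cite{Vi}). Let $f$ be a measure preserving, not necessarily invertible, map of a standard probability space, and let $A$ be a measurable $SL_2(\bbR)$-valued function on this space with $\ln\|A\|$ integrable. Suppose that the Lyapunov exponents vanish almost everywhere. Consider any invariant probability of the skew product $(y,v)\mapsto(fy,A(y)v)$, with $v$ in the projective line, which projects to the given measure on the base. Then its fiber measures $\nu_y$ satisfy $\nu_{fy}=A(y)\nu_y$ almost everywhere.

\begin{lemma}\label{lem5.1}
Let $L(\la)=0$. Then there are random probability measures $\nu_n=\nu_0\circ T^n$ on the real projective line such that $A_n(\la)\nu_{n-1}=\nu_n$ almost surely. Up to null sets, $\nu_n$ is both $\cF_{-\infty,n}$-measurable and $\cF_{n+1,\infty}$-measurable.
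\end{lemma}

\begin{proof}
The fiber is compact, so the skew product over $T$ defined by $A_1(\la)$ has an invariant probability which projects to $P$. Let $\nu_0$ be its fiber measures. Since $T$ is invertible, $A_n(\la)\nu_{n-1}=\nu_n$ almost surely.

The matrix $A_1(\la)$ depends only on $V_1$, and so this skew product has a factor over the one-sided shift of $(V_n)_{n\geq1}$. The projected invariant measure has the fiber measures $\nu^+=E(\nu_0|\cF_{1,\infty})$. By Ledrappier's theorem, $\nu^+\circ T=A_1(\la)\nu^+$. Hence for all $n\geq0$,
\[
E(\nu_0|\cF_{1-n,\infty})=A_{-n,0}(\la)E(\nu_{-n}|\cF_{1-n,\infty})=A_{-n,0}(\la)(\nu^+\circ T^{-n})=\nu^+.
\]
Letting $n\to\infty$ we obtain $\nu_0=\nu^+$ by martingale convergence. The same argument for $T^{-1}$ and $A_0(\la)^{-1}$ shows that $\nu_0$ is $\cF_{-\infty,0}$-measurable.
\end{proof}

Take $r$ and $m$ as in Theorem \ref{thm2.2} and put $k=(r+1)m-1$. On an extension of the probability space construct sequences $V^{(0)}=V,V^{(1)},V^{(2)}$ which coincide outside of $[1,k]$ and are conditionally independent and identically distributed given these common values. In the same way construct $W^{(0)}=V,W^{(1)},W^{(2)}$ for the window $[1-k,0]$. Each of these sequences has the distribution $P$, and the construction does not involve the energy.

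We claim that with positive probability the three sequences $V^{(s)}$ are distinct and so are the three sequences $W^{(s)}$. Let $O$ be the pair $((V_n)_{n\leq0},(V_n)_{n>k})$, and let $Y=(V_m,V_{2m},\dots,V_{rm})$. Using a regular conditional distribution put $h(o,y)=P\{Y=y\,|\,O=o\}$. Then for $s\neq s'$,
\[
P\{V^{(s)}=V^{(s')}\}\leq Eh(O,Y).
\]
Apply (\ref{3.1}) to the two components of $O$ and the $r$ components of $Y$. If $\tilde Y$ consists of $r$ independent copies of $V_0$, then $Eh(o,\tilde Y)\leq q^r$ for every $o$, because $\sum_yh(o,y)\leq1$. Hence
\[
Eh(O,Y)\leq q^r+(r+1)\be(m)<1/6.
\]
The same bound holds for the other window. There are six pairs in all, and the claim follows.

For $0\leq s<s'\leq2$ define the following matrices, whose entries are polynomials in $z$:
\[
g_{ss'}=A_{-k,0}(z;W^{(s)})A_{-k,0}(z;W^{(s')})^{-1},\qquad
h_{ss'}=A_{0,k}(z;V^{(s)})^{-1}A_{0,k}(z;V^{(s')}).
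\]
Here the second argument indicates the potential. Let $\Pi(z)$ be the product of the nine polynomials $\det(gh-hg)$, where $g$ is one of the $g_{ss'}$ and $h$ is one of the $h_{ss'}$. By the claim and Lemma \ref{lem7.2}, with positive probability $\Pi$ is a nonzero polynomial of degree at most $72(k-1)$. We will show that
\begin{equation}\label{5.1}
\Pi(\la)=0\quad\mbox{almost surely whenever }L(\la)=0.
\end{equation}
This proves the theorem. Indeed, if $L$ had $72(k-1)+1$ zeros, then almost surely $\Pi$ would vanish at all of them simultaneously.

Let $L(\la)=0$. By Lemma \ref{lem5.1}, $\nu_0$ is almost surely a function of the coordinates $n\leq0$, and $\nu_k$ is almost surely a function of the coordinates $n>k$. Thus they take the same values at $V^{(0)}$, $V^{(1)}$ and $V^{(2)}$, and each matrix $A_{0,k}(\la;V^{(s)})$ maps $\nu_0(V)$ to $\nu_k(V)$. Similarly, $\nu_{-k}$ is a function of the coordinates $n\leq-k$ and $\nu_0$ is a function of the coordinates $n\geq1$. So each matrix $A_{-k,0}(\la;W^{(s)})$ maps $\nu_{-k}(V)$ to $\nu_0(V)$. It follows that all $g_{ss'}$ and $h_{ss'}$, evaluated at $\la$, preserve $\nu_0(V)$.

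By Lemma \ref{lem7.3} there are three possibilities. If the stabilizer of $\nu_0(V)$ is commutative, then $gh-hg=0$ for all nine pairs. If $\nu_0(V)$ is a point mass, then $g$ and $h$ have a common eigenvector, which is annihilated by $gh-hg$. Finally, suppose that the support of $\nu_0(V)$ consists of two points. Two of the three matrices $A_{0,k}(\la;V^{(s)})$ map these points in the same way onto the support of $\nu_k(V)$. So one of the $h_{ss'}$ fixes both points. For the same reason one of the $g_{ss'}$ fixes both points, and these two matrices have a common eigenvector. In each case $\Pi(\la)=0$, which gives (\ref{5.1}). \qed

\section{Proofs of Theorem \ref{thm2.1} and Corollary \ref{cor2.3}}\label{sec6}

Fix $R,\gam,\gam'$ and $M$ as in Section \ref{sec4}. Suppose that $(\om,\la)$ satisfies (\ref{4.2}) for some $x$ and all $j\geq J$, and let $u$ be a nonzero polynomially bounded solution of $H_\om u=\la u$. Put $a(j,k)=\ln\|\bar u_{x+k\ell_j}\|$, so that $a(j+1,k)=a(j,2k)$. By (\ref{3.6}), for $j\geq J$,
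\begin{equation}\label{6.1}
a(j,k)+\gam\ell_j\leq\max\big(a(j,k-1),a(j,k+1)\big),\qquad K\leq k\leq2K+1.
\end{equation}
We claim that
\begin{equation}\label{6.2}
-\gam'\ell_j\leq a(j,k+1)-a(j,k)\leq-\gam\ell_j\quad\mbox{for }j\geq J,\ K\leq k<2K.
\end{equation}

The left inequality follows from (\ref{3.5}). Suppose that the right one fails for some $(j,k)$. Applying (\ref{6.1}) successively at $k+1,k+2,\dots,2K+1$ we find that
\[
a(j,s+1)-a(j,s)\geq\gam\ell_j\quad\mbox{for }k+1\leq s\leq2K+1.
\]
The last two of these inequalities add up to $a(j+1,K+1)-a(j+1,K)\geq\gam\ell_{j+1}$. In particular, the right inequality in (\ref{6.2}) fails for $(j+1,K)$, and the argument can be repeated at each larger scale. Summing the increments we get $a(i+1,K)\geq a(i,K)+\gam K\ell_i$ for all $i>j$. This contradicts the polynomial bound, and (\ref{6.2}) follows.

The intervals $[x+k\ell_j,x+(k+1)\ell_j)$ with $j\geq J$ and $K\leq k<2K$ partition a half line. The one which contains $n$ has length $\ell_j\leq n/K$. By (\ref{3.5}), on this interval $\ln\|\bar u_n\|$ differs from its value at the left endpoint by at most $\gam'\ell_j$. Summing (\ref{6.2}) we conclude that
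\begin{equation}\label{6.3}
-\gam'-\frac{\gam'}K\leq\liminf_{n\to\infty}\frac{\ln\|\bar u_n\|}n\leq\limsup_{n\to\infty}\frac{\ln\|\bar u_n\|}n\leq-\gam+\frac{2\gam'}K.
\end{equation}

Now apply Proposition \ref{prop4.1} for all integers $R\geq1$, all rational $0<\gam<\gam'$ and all admissible $M$. These are countably many choices, and $K\to\infty$ as $M\to\infty$. By Theorem \ref{thm2.2} and since $N$ has no atoms, $L(\la)>0$ for $\bbQ$-almost all $(\om,\la)$. Hence (\ref{6.3}) shows that for $\bbQ$-almost all $(\om,\la)$ every nonzero polynomially bounded solution satisfies (\ref{2.3}) as $n\to+\infty$.

The reflected potential $(V_{-n})$ also satisfies (\ref{2.1}) and (\ref{2.2}), and it has the same spectral measure at $\chi_0$. It has the same Lyapunov exponent as well, because $A_n^{\top}=\Lambda A_n\Lambda$ with $\Lambda=\operatorname{diag}(1,-1)$. So the same conclusion holds as $n\to-\infty$.

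By the Schnol--Berezanskii theorem it follows that, with probability one, $\mu_\om$-almost every $\la$ is an eigenvalue of $H_\om$. There are only countably many eigenvalues, and so $\mu_\om$ is pure point. By stationarity, with probability one all this holds for the spectral measures at all the vectors $\chi_n$. Thus $H_\om$ has pure point spectrum. Each eigenvalue is an atom of one of these measures, so its eigenfunctions satisfy (\ref{2.3}). Theorem \ref{thm2.1} is proved. \qed

A stationary aperiodic Harris recurrent chain is absolutely regular (see Section 3.2 of \cite{Br}). The coefficient $\be(m)$ of the sequence $F(X_n,\dots,X_{n+r})$ does not exceed the coefficient $\be(m-r)$ of the chain. Hence (\ref{2.1}) holds, and Corollary \ref{cor2.3} follows. \qed

\section{Appendix}\label{sec7}

\subsection{Applications}
Condition (\ref{2.1}) is implied by finite dependence, $\psi$-mixing, $\phi$-mixing and information regularity (see \cite{Br}). It is inherited by Borel functions of finitely many consecutive coordinates. In the examples below we always assume (\ref{2.2}).

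Corollary \ref{cor2.3} covers hidden Markov potentials and functions of any stationary irreducible aperiodic chain on a countable state space. In particular, it covers potentials which are constant between the epochs of a stationary aperiodic renewal process and take i.i.d. values on successive intervals. The gaps need only have a finite mean. Then long constant stretches may have probabilities which decay slower than any exponential, and the exponential large deviations bounds for transfer matrices used in the i.i.d. theory can fail.

Next, let $V$ be a finitary factor of an i.i.d. sequence $(\xi_n)$ whose coding radius $r_0$ has a finite mean. Compute $(V_n)_{n\leq0}$ after resampling the $\xi_n$ with $n>m/2$, and compute $(V_n)_{n\geq m}$ after resampling, independently, the $\xi_n$ with $n\leq m/2$. The two results are independent, and they agree with the original ones unless some coding window crosses the point $m/2$. Hence
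\[
\be(m)\leq2\sum_{s\geq0}P\{r_0\geq m/2+s\}\to0.
\]
So our theorems extend the spectral localization of \cite{DGK} from block factors to all such factors.

They apply also to $V_n=F(X_n)$, where $F$ is a Borel function, for instance the sign, and $X$ is a stationary Gaussian sequence with spectral density $e^{\varphi}$ such that $\sum_k|k||\hat\varphi(k)|^2<\infty$. Such Gaussian sequences are absolutely regular (see \cite{IR}). In dynamical terms, any function which is constant on the elements of a finite weak Bernoulli partition generates a potential satisfying (\ref{2.1}).

\subsection{Some properties of unimodular matrices}
Let $e_1,e_2$ be the standard basis of $\bbC^2$. The first lemma is in the spirit of the avalanche principle of \cite{GS}, and the third one goes back to Furstenberg \cite{Fu}.

\begin{lemma}\label{lem7.1}
If $A,B\in SL_2(\bbC)$ and $\|v\|=1$ then
\[
\|BA\|\leq(\|A\|+\|B\|)\max(\|Bv\|,\|A^{-1}v\|).
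\]
\end{lemma}

\begin{proof}
Take $G\in SU(2)$ with $Ge_1=v$. Replacing $B$ by $BG$ and $A$ by $G^{-1}A$ we may assume that $v=e_1$. Now $BA=(Be_1)(e_1^\top A)+(Be_2)(e_2^\top A)$, and $\|e_2^\top A\|=\|A^{-1}e_1\|$ because $\det A=1$.
\end{proof}

\begin{lemma}\label{lem7.2}
Let $A,A'$ be the transfer matrices of two different words of length $k$, and let $B,B'$ be another such pair. Put $h=A'^{-1}A$ and $g=BB'^{-1}$. Then $\det(gh-hg)$ is a nonzero polynomial in $z$ of degree at most $8(k-1)$.
\end{lemma}

\begin{proof}
Write $A=A_k\cdots A_1$ and $A'=A'_k\cdots A'_1$, and let $y$ and $y'$ be the corresponding words. A direct computation gives
\[
A_s'^{-1}A_s=I+(y_s-y'_s)e_2e_1^\top,\qquad A_sA_s'^{-1}=I+(y'_s-y_s)e_1e_2^\top.
\]
As $z\to\infty$ we have $A_s=ze_1e_1^\top+O(1)$ and $A_s'^{-1}=ze_2e_2^\top+O(1)$. By telescoping,
\[
h-I=\sum_{s=1}^kA_{0,s-1}'^{-1}(A_s'^{-1}A_s-I)A_{0,s-1}
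=\sum_{s=1}^k(y_s-y'_s)z^{2s-2}\big(e_2e_1^\top+O(1/z)\big).
\]
Taking the largest $s$ with $y_s\neq y'_s$ we see that $h-I=c_1z^{d_1}(e_2e_1^\top+O(1/z))$, where $c_1\neq0$ and $0\leq d_1\leq2k-2$. Telescoping from the other end gives in the same way $g-I=c_2z^{d_2}(e_1e_2^\top+O(1/z))$, where $c_2\neq0$ and $0\leq d_2\leq2k-2$. Therefore
\[
gh-hg=(g-I)(h-I)-(h-I)(g-I)=c_1c_2z^{d_1+d_2}\big(\operatorname{diag}(1,-1)+O(1/z)\big),
\]
and the determinant has degree exactly $2(d_1+d_2)$.
\end{proof}

\begin{lemma}\label{lem7.3}
Let $\nu$ be a probability measure on the real projective line. Then either its stabilizer in $SL_2(\bbR)$ is commutative or its support contains at most two points.
\end{lemma}

\begin{proof}
A bounded subgroup preserves an inner product, so it is conjugate to a subgroup of $SO(2)$ and is commutative. Suppose now that $g_n\nu=\nu$ and $\|g_n\|\to\infty$. Along a subsequence, $g_n/\|g_n\|$ converges to a matrix of rank one, with image $p$ and kernel $p'$, and $g_np'$ converges to a point $p''$. Then $g_ny\to p$ for all $y\neq p'$. Hence $\nu=\lim g_n\nu$ is carried by $\{p,p''\}$.
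\end{proof}

\end{document}
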